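\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\parskip \medskipamount
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Part}{\mathcal{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sumtr}{\sideset{}{^*}\sum}

\begin{document}

\title{The minimal spanning arborescence of $\Z^4$ is a single tree}
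\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give independent exponential weights to the oriented edges of $\Z^4$ and consider the wired minimal spanning arborescence, the directed version of the minimal spanning forest. We prove that it is almost surely a single tree with one end, and that four is the largest dimension in which this happens. This is the counterpart of the critical case of Pemantle's theorem on the uniform spanning forest. As a consequence, two independent loop contracting random walks on $\Z^4$ intersect almost surely.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns the connectivity of the minimal spanning arborescence in four dimensions. To explain why this dimension is special, we first recall what happens for the uniform spanning forest.

In 1991 Pemantle~\cite{Pem} proved that the uniform spanning forest of $\Z^d$ is a single tree for $d\le4$ and has infinitely many trees for $d\ge5$. Its branches are loop-erased random walks, so the answer is decided by whether two independent walks meet. For $d\ge3$, two simple random walks from the origin have on average
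\[
\asymp\quad\sum_{|x|\le r}\frac{1}{(1+|x|)^{2d-4}}
\]
intersections within distance $r$. This sum is bounded for $d\ge5$, and for $d=4$ it diverges only logarithmically.

Much less is known about spanning trees that are defined by optimisation. The minimal spanning forest is connected on $\Z^2$ (see~\cite{LPSmsf}) and was recently shown to be disconnected in high dimensions~\cite{MSF}, but as far as we know the dimension at which this changes has not been determined. We study its directed version. Throughout, an \emph{edge} is an ordered pair $e=(e^-,e^+)$ of neighbours in $\Z^d$, and $\partial A$ is the set of edges from $A$ to its complement.

\begin{definition}[Minimal spanning arborescence]\label{def:MSA}
Let $(\omega_e)$ be iid exponential random variables of mean 1, indexed by the edges of $\Z^d$. An \emph{arborescence} of a finite set $\Lambda$ is a choice of one outgoing edge at each vertex of $\Lambda$ which creates no cycle. Let $T_\Lambda$ be the arborescence of least total weight. If the outgoing edge of each vertex is eventually constant as $\Lambda\uparrow\Z^d$, we call the limit $T$ the \emph{wired minimal spanning arborescence} (MSA).
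\end{definition}

The set $T_\Lambda$ can be found by the cycle contraction algorithm of Chu and Liu~\cite{CL}, Edmonds~\cite{Edm} and Bock~\cite{Bock}. In 2024 Ray and Sen~\cite{RS} began the study of the MSA on infinite graphs. They observed that running this algorithm along one branch gives the following process.

\begin{definition}[Loop contracting random walk]\label{def:LCRW}
The \emph{loop contracting random walk} (LCRW) from $x$ keeps a sequence $(B_1,\dots,B_k)$ of disjoint finite sets, initially $(\{x\})$. At each step it picks a uniform edge $e\in\partial B_k$. If $e^+\in B_j$ for some $j$, then $B_j,\dots,B_k$ are replaced by their union. Otherwise $\{e^+\}$ is appended to the sequence. We write $X_0=x,X_1,X_2,\dots$ for the distinct vertices in the order in which they are reached, and $\R(x)=\{X_n:n\ge0\}$ for the range.
\end{definition}

Our main result is the following.

\begin{maintheorem}\label{thm:tree}
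Almost surely the wired minimal spanning arborescence of $\Z^4$ exists and is a single tree with one end.
\end{maintheorem}

In terms of the walk, connectivity takes the following form.

\begin{maintheorem}\label{thm:intersect}
The ranges of two independent loop contracting random walks on $\Z^4$, started from any two vertices, intersect almost surely.
\end{maintheorem}

The dimension cannot be increased. This is much easier to prove, and we include it to show that Theorem~\ref{thm:tree} is the critical case.

\begin{proposition}\label{pro:high}
For $d\ge5$, almost surely the wired minimal spanning arborescence of $\Z^d$ exists and has infinitely many trees.
\end{proposition}

Ray and Sen~\cite{RS} proved that the wired MSA exists on a class of transient trees. They also showed that on nonamenable unimodular graphs it has infinitely many one-ended trees, provided that the LCRW is transient. They conjectured transience on every transient transitive graph~\cite[Conjecture 7.1]{RS}, and we verify this on $\Z^d$, $d\ge4$, as a preliminary step. In 2026 Bagchi and Ray~\cite{BR} identified the local limit of the MSA of the complete graph, and Bagchi, de la Fuente and Krishnan~\cite{BFK} proved a central limit theorem for its weight. We are not aware of an earlier result on the number of trees in $\Z^4$.

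The closest result for another model is due to Halberstam and Hutchcroft~\cite{HH}. In their work on the arboreal gas they showed that the uniform spanning forest of any translation-invariant connected random \emph{subgraph} of $\Z^4$ is connected. We will instead meet the uniform spanning forest of a random \emph{contraction} of $\Z^4$. Contraction lets a walk make long jumps, so the diffusive bound that is available for subgraphs is lost.

\subsection{Further directions}

Our proof gives no rate for the decay of the non-intersection probability. It is natural to expect a power of the logarithm, as for simple random walks~\cite{Law}, and it would be interesting to find the exponent. We use the four-dimensional Sobolev inequality throughout, and we do not treat $d\le3$.

\subsection{Overview}

We start from an exact description of the model. The algorithm contracts $\Z^d$ into sets that we call blocks. Given the final blocks, the edges of $T$ between them form the wired uniform spanning forest of the contracted graph $H$. Moreover, the expected Green's function of $H$ is a sum over self-avoiding chains of blocks, with product weights.

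If the diameter of a block had a finite second moment, the walk on $H$ would be diffusive. However, a simple random walk in $\Z^4$ returns from distance $r$ with probability $\asymp r^{-2}$, so one expects this moment to be on the border of diverging. The sum that counts intersections is also on the border, so we cannot afford to lose powers of the logarithm. The main step is the following result.

\begin{maintheorem}\label{thm:bubble}
On $\Z^4$ we have $\sum_{z}\PP(z\in\R(0))^2=\infty$.
\end{maintheorem}

This sum is the analogue of the bubble diagram of the self-avoiding walk~\cite[Section 1.5]{MS}. For the Ising model, divergence of the bubble diagram in four dimensions was proved by Duminil-Copin and Panis~\cite{DP}, by a different method. We assume that the sum is finite and reach a contradiction in two steps.

\subsubsection*{Step 1: bounding the volume of the blocks}

To cut a chain into independent parts we have to cut at a block, and this costs a moment $M$ of the block size. We attach two disjoint arms to any large block, and use them to bound $M$ by the second moment of the potential at a typical point of the walk. Reversing the walk bounds the same second moment by a constant plus a small multiple of $M$. Hence $M$ is finite.

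\subsubsection*{Step 2: bounding the spread of the blocks}

The Dirichlet principle bounds the displacement of a chain in terms of the spatial variance $D$ of the blocks. Conversely, a block is a cycle of smaller blocks, so $D$ is bounded in terms of the displacement of chains. A finite bubble makes the second bound gain a small factor at large scales. Hence $D$ is finite and chains are diffusive. In four dimensions this forces the bubble to be infinite.

\subsubsection*{Step 3: from expected to almost sure intersections}

Theorem~\ref{thm:bubble} is an averaged statement, and the divergence could in principle come from rare environments. We exclude this by a determinantal inequality which decorrelates the Green's function of $H$ at different scales. We conclude with Lawler's combination of a last exit decomposition and shift invariance~\cite[Chapter 3]{Law}.

\subsection{Organisation}

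Section~\ref{sec:prelim} sets up blocks, chains and Green's functions. Theorem~\ref{thm:bubble} is proved in Section~\ref{sec:bubble}, and the other results in Section~\ref{sec:tree}. Section~\ref{sec:weights} comments on the weight distribution. Two auxiliary proofs are given in the appendices.

\section{Some notation and preliminary results}\label{sec:prelim}

In this section $d\ge4$. We write $a\lesssim b$ if $a\le Cb$, where $C$ depends only on $d$. The positive constants $c$ and $C$ may change from line to line. For a function $f$ and a set $S$ we write $f(S)=\sum_{x\in S}f(x)$. Let $\En(f)=\frac12\sum_e|f(e^+)-f(e^-)|^2$ and $\psi(x)=(1+|x|^2)^{-1}$. Every finitely supported $f$ satisfies
\begin{equation}\label{eq:Sobolev}
\|f\|_4^2\le\|f\|_{2d/(d-2)}^2\lesssim\En(f),\qquad\qquad f(S)^2\lesssim\En(f)\sum_{x,y\in S}\psi(x-y).
\end{equation}
The first bound is the Sobolev inequality. The second is Cauchy--Schwarz, together with the fact that the Green's function of $\Z^d$ is $\lesssim\psi$. We refer to~\cite{LP} for electrical networks, Wilson's algorithm and the mass transport principle.

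\subsection{Blocks}

Blocks are defined recursively. Every singleton is a \emph{block}. Suppose that $B_1,\dots,B_k$ are disjoint blocks, $k\ge2$, and that $e_i$ is an edge from $B_i$ to $B_{i+1}$, with indices modulo $k$. Then the cyclic sequence $A=(B_1,e_1,\dots,B_k,e_k)$ is a block, and $B_1,\dots,B_k$ are its \emph{children}. The \emph{sub-blocks} of $A$ are $A$ and all its descendants. We use the same letter for a block and for its set of vertices, which is finite and connected. Define
\[
w(\{x\})=1,\qquad w(A)=\prod_{i=1}^k\kappa(B_i),\qquad\kappa(A)=\frac{w(A)}{|\partial A|}.
\]

Next we say when a block \emph{occurs} for the weights $\omega$. An occurring block $B$ has residual weights on $\partial B$, and its \emph{exit edge} is the edge of least residual weight. Singletons always occur, with residual weights $\omega_e$. The block $A$ above occurs if each $B_i$ occurs and has exit edge $e_i$. In that case the residual weight for $A$ of an edge $e\in\partial A\cap\partial B_i$ is its residual weight for $B_i$ minus that of $e_i$.

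All of this depends only on the weights of edges starting in $A$. By induction and the memoryless property, given that $A$ occurs its residual weights are iid exponentials. Hence $A$ occurs with probability $w(A)$, and it occurs with a prescribed exit edge with probability $\kappa(A)$. These events are independent for disjoint blocks.

The algorithm of~\cite{CL,Edm,Bock} (see~\cite[Section 3]{RS}) starts from the partition of a finite set $\Lambda$ into singletons. As long as the exit edges of some current blocks form a cycle, it replaces these blocks by the block that they form. At the end, $T_\Lambda$ is obtained by undoing the contractions. We only need the following consequence. For each final block $B$, the edges of $T_\Lambda$ starting in $B$ are determined by $B$ and its exit edge $e$, and they consist of $e$ and a spanning tree of $B$ directed towards $e^-$.

A \emph{configuration} in $\Lambda$ is a partition $\pi$ of $\Lambda$ into blocks, together with one edge of $\partial B$ for each $B\in\pi$, such that these edges form no cycle of blocks.

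\begin{lemma}\label{lem:blocks}
Every run of the algorithm in $\Lambda$ creates all the occurring blocks contained in $\Lambda$. In particular the final partition $\Part_\Lambda$ does not depend on the run, and if two occurring blocks intersect then one is a sub-block of the other. The partition $\Part_\Lambda$ with its exit edges equals a given configuration with probability $\prod_{B\in\pi}\kappa(B)$.
\end{lemma}

\begin{proof}
Let $A=(B_1,e_1,\dots,B_k,e_k)$ occur, and assume by induction that its children are created. They cannot all be final, since they form a cycle. Consider the first contracted cycle that has one of them, say $B_i$, as a member. The next member $B'$ of this cycle contains $e_i^+$, so $B'$ and $B_{i+1}$ are nested. If $B'$ were strictly larger, $B_{i+1}$ would have been contracted earlier. If it were strictly smaller, its parent would lie inside $B_{i+1}$, but its parent contains $B_i$. So $B'=B_{i+1}$, and continuing around the cycle we see that the new block is $A$.

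For the last claim, suppose that the blocks of $\pi$ occur with the prescribed exit edges. Then there is a run that creates these blocks and stops. The converse is clear.
\end{proof}

Two consequences will be used repeatedly. Firstly, the weights $\prod_{B\in\pi}\kappa(B)$ of all configurations in any finite set add up to 1. Secondly, let $H_\Lambda$ be the multigraph obtained from $\Z^d$ by contracting $\Lambda^c$ and each block of $\Part_\Lambda$. Since the weight of a configuration depends only on $\pi$,
\begin{equation}\label{eq:UST}
\text{given $\Part_\Lambda$, the exit edges of its blocks form a uniform spanning tree of $H_\Lambda$.}
\end{equation}

\subsection{Chains and capacity}

A \emph{chain} is a sequence $\gamma=(B_1,e_1,\dots,e_{k-1},B_k)$, where $k\ge1$, the $B_i$ are disjoint blocks, and $e_i$ is an edge from $B_i$ to $B_{i+1}$. Its vertex set is $V(\gamma)=\bigcup_iB_i$, its \emph{volume} is $|\gamma|=|V(\gamma)|$, and its \emph{weight} is $\kappa(\gamma)=\prod_i\kappa(B_i)$. Let $g(y-x)$ be the total weight of the chains with $x\in B_1$ and $y\in B_k$.

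We construct the LCRW from the weights, by always following the exit edge of the last block. When it reaches $X_n$, $n\ge1$, its \emph{state} is a chain with vertex set $\{X_0,\dots,X_{n-1}\}$, together with an edge from the last block to $X_n$.

\begin{lemma}\label{lem:state}
Let $\gamma$ be a chain of volume $n$ with $x\in B_1$, and let $e$ be an edge from its last block to $V(\gamma)^c$. The LCRW from $x$ has state $(\gamma,e)$ at time $n$ if and only if the blocks of $\gamma$ occur with exit edges $e_1,\dots,e_{k-1},e$. This has probability $\kappa(\gamma)$.
\end{lemma}

\begin{proof}
The condition is clearly necessary. For any finite $\Lambda\ni x$, the LCRW stopped on leaving $\Lambda$ is the beginning of a run of the algorithm in $\Lambda$. The blocks that it holds at that time lead to $\Lambda^c$, so they are final. Hence its state is the path of blocks of $\Part_\Lambda$ from $x$ to $\Lambda^c$. For sufficiency, take $\Lambda=V(\gamma)$.
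\end{proof}

Appending the block $\{y\}$ to a state that ends at $y$, we get
\begin{equation}\label{eq:range_g}
\PP(y\in\R(x))\le2d\,g(y-x).
\end{equation}
For a finite nonempty set $S$ let
\[
h_S(x)=\PP(\R(x)\cap S\ne\emptyset),\qquad\cp(S)=\sum_{e\in\partial S}\bigl(1-h_S(e^+)\bigr).
\]
A block is \emph{maximal} if it occurs and is not a child of an occurring block.

\begin{lemma}\label{lem:cap}
A block $B$ is maximal with probability $\kappa(B)\cp(B)$. Also, for every finite nonempty $S$,
\[
|S|^{1/2}\le\|h_S\|_4^2\lesssim\cp(S)\qquad\text{and}\qquad|S|^2\lesssim\cp(S)\sum_{x,y\in S}\psi(x-y).
\]
\end{lemma}

\begin{proof}
Suppose that $B$ occurs with exit edge $e$. By Lemma~\ref{lem:state}, it has an occurring parent if and only if the LCRW from $e^+$ hits $B$. This event depends only on edges starting outside $B$, which gives the first claim.

Let $Q\supseteq S$ be a box and $\Lambda=Q\setminus S$. Let $f(x)$ be the conditional probability given $\Part_\Lambda$ that the LCRW from $x$ hits $S$ before leaving $Q$. By~\eqref{eq:UST} and Wilson's algorithm, $f$ is constant on blocks and harmonic on the contracted graph, with boundary values 1 on $S$ and 0 on $Q^c$. Hence $\En(f)=\sum_{e\in\partial S}(1-f(e^+))$, and by Jensen's inequality $\En(\EE f)\le\sum_{e\in\partial S}(1-\EE f(e^+))$. Now apply~\eqref{eq:Sobolev} to $\EE f$, which increases to $h_S$ as $Q\uparrow\Z^d$.
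\end{proof}

The next result says that the LCRW is transient. It is proved in Appendix~\ref{app:finite}.

\begin{proposition}\label{pro:finite}
Almost surely every vertex belongs to a maximal block.
\end{proposition}

Let $\Part$ be the partition into maximal blocks, and let $H$ be the locally finite multigraph obtained by contracting them. A maximal block belongs to $\Part_\Lambda$ as soon as it is contained in $\Lambda$. Therefore the limit $T$ in Definition~\ref{def:MSA} exists. By Lemma~\ref{lem:state}, $\R(x)$ is the union of the maximal blocks met by the path of $T$ from $x$.

\subsection{Green's functions}

We normalise Green's functions as inverses of the graph Laplacian, and we regard functions on $H$ as functions on $\Z^d$ that are constant on blocks. We write $G\phi(x)=\sum_{y\in\Z^d}G(x,y)\phi(y)$.

\begin{lemma}\label{lem:Green}
Almost surely $H$ is transient, and its Green's function $G$ satisfies
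\begin{equation}\label{eq:G_bounds}
\|G\phi\|_4\lesssim\|\phi\|_{4/3},\qquad\En\bigl(G(x,\cdot)\wedge t\bigr)\le t,\qquad|\{y:G(x,y)>t\}|\lesssim t^{-d/(d-2)}
\end{equation}
for all finitely supported $\phi$, all $x$ and all $t>0$. Moreover $\EE G(x,y)=g(y-x)$, and
\begin{equation}\label{eq:det}
\EE\bigl[G(x,y)G(x',y')\bigr]\le g(y-x)\,g(y'-x')+\EE\bigl[G(x,y')G(x',y)\bigr].
\end{equation}
Given $\Part$, the exit edges of the maximal blocks form the wired uniform spanning forest of $H$.
\end{lemma}

\begin{proof}
Let $G_\Lambda$ be the Green's function of $H_\Lambda$, killed on $\Lambda^c$. If $f$ is constant on the blocks of $\Part_\Lambda$ and vanishes outside $\Lambda$, then $\En(G_\Lambda\phi,f)=\langle\phi,f\rangle$. Taking $f=G_\Lambda\phi$ and using~\eqref{eq:Sobolev} gives the first bound in~\eqref{eq:G_bounds} for $G_\Lambda$. In particular $G_\Lambda\lesssim1$. For $u=G_\Lambda(x,\cdot)$ we get $\En(u\wedge t)\le\En(u,u\wedge t)\le t$, and~\eqref{eq:Sobolev} applied to $u\wedge t$ gives the third bound.

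Let $\Lambda\uparrow\Z^d$. Any subsequential pointwise limit of $G_\Lambda(x,\cdot)$ is a nonnegative function on $H$ that vanishes at infinity and whose Laplacian is a unit mass at the block of $x$. By the maximum principle, $H$ is transient and this function is $G(x,\cdot)$. So $G_\Lambda\to G$ pointwise and boundedly, and~\eqref{eq:G_bounds} follows by Fatou's lemma.

Let $\tau$ be the number of spanning trees of $H_\Lambda$, so that $\PP(\Part_\Lambda=\pi)=\tau\prod_{B\in\pi}\kappa(B)$. The all minors matrix-tree theorem~\cite{Cha} gives
\begin{align*}
\tau\,G_\Lambda(x,y)&=F(xy),\\
\tau\bigl(G_\Lambda(x,y)G_\Lambda(x',y')-G_\Lambda(x,y')G_\Lambda(x',y)\bigr)&=F(xy\,|\,x'y')-F(xy'\,|\,x'y).
\end{align*}
Here $F(xy)$ counts the spanning forests of $H_\Lambda$ with two trees, containing $\Lambda^c$ and $\{x,y\}$ respectively. Similarly $F(xy\,|\,x'y')$ counts those with three trees, containing $\Lambda^c$, $\{x,y\}$ and $\{x',y'\}$ respectively. A partition $\pi$ with a forest counted by $F(xy)$ is the same thing as a chain $\gamma$ in $\Lambda$ from $x$ to $y$ with a configuration in $\Lambda\setminus V(\gamma)$. The configurations have total weight 1, so $\EE G_\Lambda(x,y)$ is the total weight of such chains. In the same way $\EE[F(xy\,|\,x'y')/\tau]$ is the total weight of the pairs of disjoint chains in $\Lambda$ from $x$ to $y$ and from $x'$ to $y'$, which is at most $g(y-x)g(y'-x')$. Passing to the limit gives $\EE G=g$ and~\eqref{eq:det}.

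Finally, by the transfer current theorem~\cite{BP}, the probability that the tree in~\eqref{eq:UST} contains given edges is the determinant of the matrix of double gradients of $G_\Lambda$ along these edges. The wired spanning forest of $H$ is described by the same determinants for $G$~\cite{BLPS}. The last claim follows, since $\Part_\Lambda$ and its exit edges converge locally almost surely.
\end{proof}

\section{Proof of Theorem~\ref{thm:bubble}}\label{sec:bubble}

In this section $d=4$. It is convenient to use chains that begin and end with an edge. A \emph{link} from $x$ to $y$ is a chain $\gamma$ with $x,y\notin V(\gamma)$, together with an edge from $x$ to its first block and an edge from its last block to $y$. We allow $x=y$. Its vertex set, volume and weight are those of the chain. A single edge is also a link, of volume 0 and weight 1. We \emph{reverse} a link by reversing the order of its blocks and the edges that join them, keeping each block as it is. This preserves the weight.

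Let $\Gamma_n(z)$ be the total weight of the links of volume $n$ from $0$ to $z$, and let $\Gamma=\sum_n\Gamma_n$. This function is symmetric, and the links through a single neighbour of $0$ show that $\Gamma(0)\ge1$. By Lemma~\ref{lem:state} we have $\Gamma(0)\le8$. For $z\neq0$, putting the block $\{0\}$ in front of a link shows that $\Gamma(z)\le8\,\PP(z\in\R(0))$. So it is enough to derive a contradiction from the assumption
\begin{equation}\label{eq:assume}
\|\Gamma\|_2<\infty,
\end{equation}
which is in force for the rest of this section. Given $\eps>0$ we write $\Gamma=\Gamma'+\Gamma''$, where $\Gamma'$ is the restriction of $\Gamma$ to a ball around $0$, chosen so that $\|\Gamma''\|_2\le\eps$.

For a finite set $S$ and $y\notin S$, let $\Gamma^S_n(y)$ be the total weight of the links $\gamma$ of volume $n$ from $S$ to $y$ with $V(\gamma)\cap S=\emptyset$. Set $\Gamma^S_n=0$ on $S$, and $\Gamma^S=\sum_n\Gamma^S_n$. Lemma~\ref{lem:state} and reversal give
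\begin{equation}\label{eq:GammaS}
\|\Gamma^S_n\|_1=\sum_{e\in\partial S}\PP_{e^+}(X_0,\dots,X_n\notin S)\ \downarrow\ \cp(S),\qquad\qquad\Gamma^S\le8h_S.
\end{equation}

We use a cutoff $\lambda=1-m\in[\frac12,1)$ and write $\kappa_\lambda(\cdot)=\lambda^{|\cdot|}\kappa(\cdot)$ for blocks and links. For a block $A$ let $z_A$ be its centre of mass, and let $\Phi(A)=\sum_{x\in A}|x-z_A|^2$. Put
\begin{equation}\label{eq:delta}
\delta(A)=\Phi(A)-\sum_B\Phi(B)=\frac1{|A|}\sum_{\{B,B'\}}|B||B'|\,|z_B-z_{B'}|^2,
\end{equation}
where the sums are over children and unordered pairs of children of $A$. Thus $\Phi(A)$ is the sum of $\delta$ over the sub-blocks of $A$. Writing $\sum^*$ for a sum over blocks modulo translation, we define
\[
M_\lambda=\sum_{B\ni0}\kappa_\lambda(B)|B|^2,\qquad\qquad D_\lambda=\sumtr_A\lambda^{|A|}w(A)\delta(A).
\]
Both increase with $\lambda$. Both are finite for $\lambda<1$, because at most one block of each size containing $0$ occurs, and $\Phi(A)\le|A|^3$. We will prove the following three results.

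\begin{proposition}\label{pro:M}
Under~\eqref{eq:assume} we have $M:=\sup_{\lambda<1}M_\lambda<\infty$.
\end{proposition}

\begin{lemma}\label{lem:Dirichlet}
We have $\sum_n\lambda^n\sum_z|z|^2\Gamma_n(z)\lesssim m^{-2}(1+D_\lambda)$.
\end{lemma}

\begin{proposition}\label{pro:D}
Under~\eqref{eq:assume} we have $\sup_{\lambda<1}D_\lambda<\infty$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:bubble}]
Assume~\eqref{eq:assume}, and consider the measure $\rho=m\sum_n\lambda^n\Gamma_n$. By~\eqref{eq:GammaS} its mass is at least $\cp(\{0\})>0$. By Lemma~\ref{lem:Dirichlet} and Proposition~\ref{pro:D} we have $\sum_z|z|^2\rho(z)\lesssim1/m$. So $\rho$ gives mass at least $c$ to a ball of radius $Cm^{-1/2}$. This ball has $\lesssim m^{-2}$ points and $\rho\le m\Gamma$, so Cauchy--Schwarz gives $c\le m\|\Gamma'\|_1+C\eps$. Letting $m\to0$ and then $\eps\to0$ gives a contradiction.
\end{proof}

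\subsection{Cutting and reversing links}

Removing a block $B$ from a link from $x$ to $z$ leaves a link from $x$ to some $a\in B$ and a link from some $b\in B$ to $z$. We get upper bounds by forgetting that these two links avoid each other. To sum over $B$ we use
\[
K_\lambda(p,q)=\sum_{B\ni0,p,q}\kappa_\lambda(B),\qquad\text{which satisfies}\qquad\sum_{p,q}K_\lambda(p,q)=M_\lambda.
\]
Writing $|B|=\sum_y\one_{y\in B}$, we see that for all $f_1,f_2\ge0$,
\begin{equation}\label{eq:cut}
\begin{split}
\sum_B\kappa_\lambda(B)|B|\,f_1(B)f_2(B)&=\sum_{p,q}K_\lambda(p,q)\sum_yf_1(y+p)f_2(y+q)\\
&\le M_\lambda\sup_v\,\langle f_1,f_2(\cdot+v)\rangle.
\end{split}
\end{equation}

We also need a translation-invariant version of the walk. For an edge $e$, under $\mathbf P_e$ we run the LCRW from $e^+$ and take an independent $\sigma$ with $\mathbf P_e(\sigma=n)=m\lambda^n$ for $n\ge0$. Let $\zeta$ be the minimum of $\sigma$ and the first $n$ with $X_n=e^-$, and let $V=\{X_n:n<\zeta\}$. For $n\le\zeta$, the edge $e$ followed by the state at time $n$ is a link $\gamma_n$ from $e^-$ to $X_n$. Define the infinite measure $\QQ=m\sum_e\mathbf P_e$. By Lemma~\ref{lem:state}, every link $\alpha$ of volume $n$ satisfies
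\begin{equation}\label{eq:Q_link}
\QQ(\zeta\ge n,\ \gamma_n=\alpha)=m\,\kappa_\lambda(\alpha),\qquad\qquad\QQ(\gamma_\zeta=\alpha)\ge m^2\kappa_\lambda(\alpha).
\end{equation}

\begin{lemma}\label{lem:Q}
There is $c_0>0$ such that for all $\lambda$, $x$ and $y$,
\[
c_0\le\QQ(x\in V)\le8,\qquad\QQ(x,y\in V)\le8\,\Gamma(y-x),\qquad\QQ(e^-=x,\ y\in V)\le m\,\Gamma(y-x).
\]
For distinct $x,y,z$, the quantity $\QQ(x,y,z\in V)$ is at most the sum of
\[
\sum_{p,q}K_\lambda(p,q)\,\Gamma(y+p-x)\,\Gamma(z-y-q)
\]
over the six orderings of the three points.
\end{lemma}

\begin{proof}
Let $F$ be finite and nonempty. Splitting according to the point of $F$ that is reached last gives
\begin{equation}\label{eq:last_point}
\mathbf P_e(F\subseteq V)=\lambda\sum_{z\in F\setminus\{e^-\}}\ \sum_\alpha\kappa_\lambda(\alpha),
\end{equation}
where $\alpha$ ranges over the links that start with $e$, end at $z$ and have $F\setminus\{z\}\subseteq V(\alpha)$. With $F=\{y\}$ this gives the third bound.

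Now multiply~\eqref{eq:last_point} by $m$, sum over $e$ and reverse $\alpha$. For $F=\{x\}$ we get $\QQ(x\in V)=\lambda m\sum_n\lambda^n\|\Gamma_n^{\{x\}}\|_1$, so the first claim follows from~\eqref{eq:GammaS}. For $|F|\ge2$ we use the second part of~\eqref{eq:Q_link}, and then~\eqref{eq:last_point} again, to get
\[
\QQ(F\subseteq V)\le\sum_{z\in F}\ \sum_{e:\,e^-=z}\mathbf P_e(F\setminus\{z\}\subseteq V)\le\sum_{z\in F}\ \sum_{x\in F\setminus\{z\}}\ \sum_\alpha\kappa_\lambda(\alpha).
\]
In the last sum $\alpha$ is a link from $z$ to $x$ with $F\setminus\{x,z\}\subseteq V(\alpha)$. For $|F|=2$ this gives the second bound when $x\ne y$, and the case $x=y$ follows from $\Gamma(0)\ge1$. For $|F|=3$ we cut $\alpha$ at the block containing the remaining point.
\end{proof}

\subsection{Bounding the volume of the blocks}

\begin{proof}[Proof of Proposition~\ref{pro:M}]
We bound $I_\lambda=\QQ\bigl[\one_{0\in V}\,\Gamma(V)^2\bigr]$ from above and below.

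\emph{Upper bound.} We have $\Gamma(V)\le\|\Gamma'\|_1+\Gamma''(V)$ and $\Gamma''(0)=0$. Expand $\Gamma''(V)^2$ as a sum over $y,z\in V$, and apply Lemma~\ref{lem:Q} to the points $0,y,z$. The terms with $y=z$ contribute $\lesssim1$. For the other terms, fix $p$, $q$ and one of the six orderings. Two applications of Cauchy--Schwarz bound the sum over $y$ and $z$ by $\eps^2\|\Gamma\|_2^2$. Hence
\begin{equation}\label{eq:I_upper}
I_\lambda\le C_\eps+12\,\eps^2\|\Gamma\|_2^2\,M_\lambda,
\end{equation}
where $C_\eps$ does not depend on $\lambda$.

\emph{Lower bound.} Let $m$ be small, let $n_0$ be a large constant, and fix a block $B$ with $n_0\le|B|\le m^{-3/2}$. Put
\[
N=|V\cap B|,\qquad u=u(B)=\frac{16}{c_0|B|}\sum_{x,y\in B}\Gamma(y-x).
\]
By Lemma~\ref{lem:Q} we have $\QQ[N]\ge c_0|B|$ and $\QQ[N^2]\le\frac12c_0|B|u$. Therefore $\QQ[N\one_{N\le u}]\ge\frac12c_0|B|$. On $\{N\ge1\}$ let $\nu$ be the first $n$ with $X_n\in B$. Define a measure on links ending in $B$ by
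\[
\mu(\alpha)=\QQ\Bigl[\frac Nu\,\one_{1\le N\le u}\,\one_{\gamma_\nu=\alpha}\Bigr].
\]
Its total mass is at least $c_0|B|/(2u)$, and $\mu(\alpha)\le m\,\kappa_\lambda(\alpha)$ by~\eqref{eq:Q_link}. Let $V^+(\alpha)$ consist of $V(\alpha)$ and the starting point of $\alpha$. Writing $N=\sum_{a\in B}\one_{a\in V}$ and using Lemma~\ref{lem:Q}, we get
\[
\mu\bigl(z\in V^+(\alpha)\bigr)\le\frac9u\,(\one_B*\Gamma)(z),\qquad\qquad\mu(\alpha\text{ starts in }B)\lesssim m|B|.
\]
By Cauchy--Schwarz $u\lesssim|B|^{1/2}\le m^{-3/4}$, so the links that start in $B$ carry a fraction $\lesssim m^{1/4}$ of the mass of $\mu$. Also,
\[
(\mu\otimes\mu)\bigl(V^+(\alpha)\cap V^+(\alpha')\ne\emptyset\bigr)\le\frac{81}{u^2}\,\|\one_B*\Gamma\|_2^2.
\]
For every $\eps$ we have $\|\one_B*\Gamma\|_2\le|B|^{1/2}\|\Gamma'\|_1+\eps|B|$, so $\|\one_B*\Gamma\|_2/|B|\to0$ uniformly as $|B|\to\infty$. We can therefore fix $n_0$ so that, for all small $m$, the pairs $(\alpha,\alpha')$ which both start outside $B$ and have $V^+(\alpha)\cap V^+(\alpha')=\emptyset$ have mass $\gtrsim|B|^2/u^2$.

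For such a pair, $\alpha$ followed by $B$ and by the reversal of $\alpha'$ is a link, and different pairs give different links. By~\eqref{eq:Q_link} and the bound $\mu\le m\kappa_\lambda$,
\[
\QQ(B\text{ is one of the blocks of }\gamma_\zeta)\gtrsim\kappa_\lambda(B)\frac{|B|^2}{u(B)^2}.
\]
These events are disjoint for different $B\ni0$, and on each of them $\Gamma(V)\ge\Gamma(B)$. The average of $\Gamma(B)$ over the $|B|$ translates of a block that contain $0$ is $c_0u(B)/16$. So Jensen's inequality gives
\[
I_\lambda\ \gtrsim\sum_{\substack{B\ni0\\n_0\le|B|\le m^{-3/2}}}\kappa_\lambda(B)|B|^2\ \ge\ M_\lambda-n_0^3-\sum_{n>m^{-3/2}}n^2\lambda^n\ \ge\ M_\lambda-C.
\]
The constants here do not depend on the $\eps$ in~\eqref{eq:I_upper}. Choosing that $\eps$ small, we get $M_\lambda\le C+\frac12M_\lambda$ for all small $m$. Since $M_\lambda$ is finite, the proposition follows.
\end{proof}

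From now on we use~\eqref{eq:cut} with $\lambda=1$, writing $K=K_1$.

\subsection{Two estimates for links}

An \emph{excursion} from $S$ is a link $\gamma$ of positive volume from $S$ to $S$ with $V(\gamma)\cap S=\emptyset$. For $a\in S$ let $v_S(a)=\sum_\gamma\kappa(\gamma)|\gamma|$, where the sum is over the excursions from $S$ that start at $a$.

\begin{lemma}\label{lem:excursion}
For every $\eta>0$ there is $C_\eta$ such that $v_S(a)\le C_\eta+\eta\cp(S)$ for all finite $S$ and all $a\in S$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:l2_cap}
\|\Gamma^S\|_2\lesssim\cp(S).
\end{equation}
Let $t=\lceil\cp(S)\rceil$, which is $\lesssim\cp(S)$ by Lemma~\ref{lem:cap}. Let $f=\sum_{n<t}\Gamma_n^S$, so that $f\le8$ and $\|f\|_1<\infty$. Call a block of a link \emph{early} if the blocks before it have fewer than $t$ vertices in total. The early blocks of $\gamma$ contain at least $|\gamma|\wedge t$ vertices.

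By~\eqref{eq:GammaS}, the difference $\|\Gamma^S_n\|_1-\cp(S)$ is the total weight of the excursions from $S$ of volume greater than $n$. We sum over $n<t$ and cut the excursions at an early block. Then~\eqref{eq:cut} and H\"older's inequality give
\[
\|f\|_1-t\cp(S)=\sum_\gamma\kappa(\gamma)\,(|\gamma|\wedge t)\le\sum_B\kappa(B)|B|\,f(B)\,\Gamma^S(B)\le M\|f\|_{4/3}\|\Gamma^S\|_4.
\]
By~\eqref{eq:GammaS} and Lemma~\ref{lem:cap}, the right-hand side is $\lesssim\|f\|_1^{3/4}\cp(S)^{1/2}$. It follows that $\|f\|_1\lesssim\cp(S)^2$, and hence $\|f\|_2\lesssim\cp(S)$. Cutting the links of volume at least $t$ at an early block, we also get
\[
t\,(\Gamma^S-f)(z)\le\sum_{p,q}K(p,q)\sum_yf(y+p)\,\Gamma(z-y-q).
\]
By Young's inequality $\|\Gamma^S-f\|_2\le M\|f\|_1\|\Gamma\|_2/t\lesssim\cp(S)$. This proves~\eqref{eq:l2_cap}.

Finally, cutting an excursion from $a$ at each of its blocks gives
\[
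v_S(a)\le M\sup_v\,\langle\Gamma,\Gamma^S(\cdot+v)\rangle\le M\bigl(8\|\Gamma'\|_1+\eps\|\Gamma^S\|_2\bigr),
\]
and we conclude by~\eqref{eq:l2_cap}.
\end{proof}

Let $\Gamma_{(0)}=\Gamma_0+\Gamma_1$ and $\Gamma_{(k)}=\sum_{2^k\le n<2^{k+1}}\Gamma_n$ for $k\ge1$. Put $s_k=2^k\|\Gamma_{(k)}\|_\infty$.

\begin{lemma}\label{lem:sup}
We have $\sum_ks_k<\infty$.
\end{lemma}

\begin{proof}
Let $k\ge3$, and consider the links from $0$ to $z$ with volume in $[2^k,2^{k+1})$. Let $M^{(k)}$ be the part of the sum defining $M$ that comes from blocks with $2^{k-3}\le|B|<2^{k+1}$. By~\eqref{eq:cut} restricted to these blocks, the links containing such a block have total weight at most $2^{3-k}M^{(k)}\|\Gamma\|_2^2$.

In any other link, the blocks preceded by fewer than $2^{k-2}$ vertices have total size at most $\frac382^k$. The same holds for the blocks followed by fewer than $2^{k-2}$ vertices. So the remaining blocks have total size at least $2^{k-2}$, and cutting at one of them leaves two links with volumes in $[2^{k-2},2^{k+1})$. Using~\eqref{eq:cut} again,
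\[
s_k\le8M^{(k)}\|\Gamma\|_2^2+4M\,\|\Gamma_{(k-2)}+\Gamma_{(k-1)}+\Gamma_{(k)}\|_2^2.
\]
This is summable, because $\sum_kM^{(k)}\le4M$ and $\sum_k\|\Gamma_{(k)}\|_2^2\le\|\Gamma\|_2^2$.
\end{proof}

\subsection{Bounding the spread of the blocks}

\begin{proof}[Proof of Lemma~\ref{lem:Dirichlet}]
Let $Q$ be a box. Let $\Lambda$ contain each vertex of $Q$ with probability $\lambda$, independently of the other vertices and of the weights. For an edge $e$ from $\Lambda^c$ to $\Lambda$, let $z(e)$ be the first vertex outside $\Lambda$ reached by the LCRW from $e^+$.

Condition on $\Lambda$ and $\Part_\Lambda$, and contract the blocks while keeping the vertices of $\Lambda^c$ distinct. By~\eqref{eq:UST} and Wilson's algorithm, $z(e)$ is distributed as the exit point of a simple random walk on this graph. So the conditional expectation $b(x,y)$ of $|\{e:e^-=x,\ z(e)=y\}|$ is symmetric in $x,y\in\Lambda^c$. It follows that the harmonic extension of the identity map of $\Lambda^c$ has energy
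\[
\sum_{x,y}b(x,y)\,x\cdot(x-y)=\frac12\sum_{x,y}b(x,y)|x-y|^2
\]
on the edges meeting $\Lambda$. By the Dirichlet principle, this is at most the energy of the extension that equals $z_B$ on each block $B$. That energy is $\lesssim|Q|+\sum_{B\in\Part_\Lambda}\Phi(B)$. By Lemma~\ref{lem:blocks}, the last sum is the sum of $\delta(A)$ over all occurring blocks $A\subseteq\Lambda$, so its expectation is at most $|Q|D_\lambda$. Hence
\[
\EE\sum_e|z(e)-e^-|^2\lesssim|Q|(1+D_\lambda).
\]
Now let $\gamma$ be a link of positive volume with distinct endpoints, lying in $Q$ together with its endpoints. With probability $m^2\kappa_\lambda(\gamma)$, its endpoints lie outside $\Lambda$, its vertex set lies inside $\Lambda$, and the LCRW from the head of its first edge leaves $\Lambda$ in the state described by $\gamma$. Summing over $\gamma$, dividing by $|Q|$ and letting $Q\uparrow\Z^4$ bounds the terms with $n\ge1$. The term $n=0$ equals 8.
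\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:D}]
We first note that
\begin{equation}\label{eq:D_cap}
\sumtr_B\kappa_\lambda(B)\cp(B)\Phi(B)\le D_\lambda.
\end{equation}
Indeed, $\lambda^{|B|}\Phi(B)$ is at most the sum of $\lambda^{|A|}\delta(A)$ over the sub-blocks $A$ of $B$. For fixed $A$, Lemma~\ref{lem:cap} shows that the sum of $\kappa(B)\cp(B)$ over all $B$ having $A$ as a sub-block is at most $w(A)$.

Let $A$ be a block. For a child $B$, let $a_B$ and $b_B$ be the vertices of $B$ at which the cycle of $A$ leaves and enters it. Removing two children $B$ and $B'$ splits the cycle into a link $\alpha$ from $a_B$ to $b_{B'}$ and a link $\alpha'$ from $a_{B'}$ to $b_B$. We label each pair so that $|\alpha|\le|\alpha'|$. Passing from $z_B$ to $z_{B'}$ via $a_B$ and $b_{B'}$ in~\eqref{eq:delta}, we get $\delta(A)\le3\delta_1(A)+3\delta_2(A)$, where
\[
\delta_1(A)=\sum_B|A\setminus B|\bigl(|a_B-z_B|^2+|b_B-z_B|^2\bigr),\qquad\delta_2(A)=\sum_{\{B,B'\}}\frac{|B||B'|}{|A|}\,|a_B-b_{B'}|^2.
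\]

\emph{The contribution of $\delta_1$.} A block $A$ with a distinguished child $B$ is the same thing as a block $B$ with an excursion $\gamma$ from $B$. Here $w(A)=\kappa(B)\kappa(\gamma)$ and $|A\setminus B|=|\gamma|$. Reversing $\gamma$ exchanges $a_B$ and $b_B$. So Lemma~\ref{lem:excursion} with $\eta=\frac1{24}$ gives
\[
3\sumtr_A\lambda^{|A|}w(A)\delta_1(A)\le6\sumtr_B\kappa_\lambda(B)\Phi(B)\Bigl(C+\frac{\cp(B)}{24}\Bigr)\le C+\frac12D_\lambda.
\]
In the last step we used~\eqref{eq:D_cap} and the bound $\cp(B)\gtrsim|B|^{1/2}$. The latter shows that the bracket is at most $\cp(B)/12$ for all but finitely many blocks modulo translation.

\emph{The contribution of $\delta_2$.} We have $\lambda^{|A|}w(A)\le\kappa(B)\kappa_\lambda(\alpha)\kappa(B')\kappa(\alpha')$. Suppose that $\alpha'$ is one of the links counted in $\Gamma_{(k)}$. Then $|A|\ge2^k$ and $|\alpha|<2^{k+1}$. Given $B$ and $B'$, such links $\alpha'$ have total weight at most $|B||B'|\,2^{-k}s_k$. Next, the sum of $\kappa(B')|B'|^2$ over the blocks containing the endpoint of $\alpha$ is $M$. The sum of $\kappa(B)|B|^2$ over $B$ modulo translation and over the starting point $a_B\in B$ is also $M$. Therefore
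\[
\sumtr_A\lambda^{|A|}w(A)\delta_2(A)\le M^2\sum_k4^{-k}s_k\sum_{n<2^{k+1}}\lambda^n\sum_z|z|^2\Gamma_n(z).
\]
Let $\lambda_k=\min(\lambda,1-2^{-k-1})$. For $n<2^{k+1}$ we have $\lambda^n\le3\lambda_k^n$. By Lemma~\ref{lem:Dirichlet} applied with $\lambda_k$, the sum over $n$ and $z$ is $\lesssim4^k(1+D_{\lambda_k})$.

Combining the two contributions, and using Lemma~\ref{lem:sup} and $D_\lambda<\infty$, we get
\[
D_\lambda\le C+C\sum_ks_kD_{\lambda_k}.
\]
Choose $k_0$ with $C\sum_{k\ge k_0}s_k\le\frac12$. For $k\ge k_0$ we use $D_{\lambda_k}\le D_\lambda$. For $k<k_0$ we use $D_{\lambda_k}\le D_{1-2^{-k-1}}$, which is a finite constant. This bounds $D_\lambda$ uniformly in $\lambda$.
\end{proof}

\section{Proof of Theorems~\ref{thm:tree} and~\ref{thm:intersect}}\label{sec:tree}

We take $d=4$, except in the proof of Proposition~\ref{pro:high}. By Theorem~\ref{thm:bubble} and~\eqref{eq:range_g} we have $\|g\|_2=\infty$. By~\eqref{eq:G_bounds}, the $i$th largest value of $G(x,\cdot)$ is $\lesssim i^{-1/2}$. Hence for every finite $S$ and every $t>0$,
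\begin{equation}\label{eq:weak}
G\one_S(x)\lesssim|S|^{1/2},\qquad\|G(x,\cdot)\one_S\|_{4/3}\lesssim|S|^{1/4},\qquad\sum_y\bigl(G(x,y)-t\bigr)_+\lesssim\frac1t.
\end{equation}

We realise the random walk on $H$ as a walk on $\Z^4$. Let $\Pi$ be the transition matrix that moves to a uniform vertex of the current maximal block, and let $P_0$ be that of simple random walk on $\Z^4$. Given $\omega$, let $Y$ be the Markov chain with transition matrix $P=\Pi P_0\Pi$, started at $0$. The matrix $P$ is symmetric and irreducible, and the blocks visited by $Y$ form a simple random walk on $H$ with holding. From a block $B$ it crosses each edge of $\partial B$ with probability $1/(8|B|)$, so
\begin{equation}\label{eq:P_Green}
\sum_{n\ge1}P^n=8G-\Pi.
\end{equation}

\begin{proposition}\label{pro:W}
Almost surely $W:=\sum_{n\ge1}G(0,Y_n)=\infty$.
\end{proposition}

\begin{lemma}\label{lem:magic}
Almost surely, two independent simple random walks on $H$, started from any two vertices, have infinitely many vertices in common with probability one.
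\end{lemma}

We first deduce the main results, and then prove these two statements.

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Existence was shown after Proposition~\ref{pro:finite}. If two independent random walks on a connected locally finite graph, started from any two vertices, intersect infinitely often almost surely, then its wired uniform spanning forest is almost surely connected (see~\cite[Section 9]{BLPS} and~\cite{LPS}). So by Lemmas~\ref{lem:Green} and~\ref{lem:magic}, the exit edges connect all the maximal blocks. Since $T$ contains a spanning tree of each maximal block, $T$ is a single tree. In particular any two of its forward paths merge.

Let $I$ be the set of vertices that lie on the forward paths of infinitely many vertices. To show that $T$ has one end it suffices to show that $I$ is empty. A vertex of $I$ has its successor in $I$ and at least one predecessor in $I$. By mass transport it has exactly one predecessor in $I$. Since forward paths merge, one of any two vertices of $I$ lies on the forward path of the other. So for a box $Q$, \eqref{eq:range_g} and~\eqref{eq:weak} give
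\[
\PP(0\in I)^2|Q|^2\le\EE|I\cap Q|^2\le2\sum_{x,y\in Q}\PP(y\in\R(x))\lesssim|Q|^{3/2}.
\]
Hence $\PP(0\in I)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intersect} and Proposition~\ref{pro:high}]
Let $d\ge4$, and consider LCRWs from $x$ and $y$. By Lemma~\ref{lem:state}, the probability that their first $n$ vertices form disjoint sets is the sum of $\kappa(\gamma)\kappa(\gamma')$ over pairs of states of volume $n$ with disjoint vertex sets. This holds whether the two walks use the same weights or independent ones. With the same weights, the ranges meet exactly when $x$ and $y$ are in the same tree. Letting $n\to\infty$ and writing $\widetilde\R$ for an independent copy of $\R$, we get
\[
\PP\bigl(\R(x)\cap\widetilde\R(y)\ne\emptyset\bigr)=\PP(x\text{ and }y\text{ are in the same tree of }T).
\]
For $d=4$ this equals 1, by Theorem~\ref{thm:tree}.

For $d\ge5$, Lemma~\ref{lem:Green} gives $g(S)\lesssim|S|^{2/d}$. So the $i$th largest value of $g$ is $\lesssim i^{2/d-1}$, and $g\in\ell^2$. By~\eqref{eq:range_g} the probability above is $\lesssim(g*g)(x-y)$, which tends to 0 as $|x-y|\to\infty$. Therefore any fixed number of sufficiently distant vertices lie in distinct trees with probability close to 1.
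\end{proof}

\subsection{Divergence of the potential along the walk}

We need the following decorrelation estimate, which is proved in Appendix~\ref{app:two}.

\begin{lemma}\label{lem:two}
Let $|S|=s^4$ and $|S'|=r^4$ with $s,r\ge1$, and let $J=\EE\sum_{y\in S}\sum_{z\in S'}G(0,y)G(y,z)$. Then
\[
J\le g(S)\sup_xg(S'-x)+Cs^2r^2\min\Bigl(\frac sr,\frac rs\Bigr)^{1/12}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{pro:W}]
By~\eqref{eq:weak} we have $g(S)\lesssim|S|^{1/2}$, so we can list the points of $\Z^4$ in decreasing order of $g$. Let $S_k$ consist of the first $16^k$ of them, and let $a_k=4^{-k}g(S_k)\lesssim1$. Outside $S_k$ we have $g\le4^{-k}a_k$, so the sum of $g^2$ over $S_{k+1}\setminus S_k$ is at most $16a_k^2$. Hence $\sum_ka_k^2=\infty$. For a large integer $L$ put
\[
\beta=\sum_{k\le L}a_k^2,\qquad\phi=\sum_{k\le L}4^{-k}a_k\one_{S_k},\qquad N=\sum_{n\ge1}\phi(Y_n).
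\]
Then $\|\phi\|_\infty\lesssim1$, $\langle g,\phi\rangle=\beta$ and $\|\phi\|_2^2=\sum_{j,k\le L}a_ja_k4^{-|j-k|}\lesssim\beta$. By the choice of $S_k$ we have $\sup_xg(S_k-x)=g(S_k)$. So Lemma~\ref{lem:two} gives
\[
\EE\sum_{y,z}G(0,y)\phi(y)G(y,z)\phi(z)\le\beta^2+C\sum_{j,k\le L}a_ja_k2^{-|j-k|/12}\le\beta^2+C\beta.
\]
By~\eqref{eq:P_Green} and the Markov property, $\EE N\ge8\beta-C$ and $\EE N^2\lesssim\beta^2+\beta$. The Paley--Zygmund inequality gives $\PP(N\ge\beta)\ge c$ for all large $L$.

For $\eps>0$ we have $N\le W/\eps+N'$, where $N'$ is the sum of $\phi(Y_n)$ over those $n\ge1$ with $G(0,Y_n)<\eps\phi(Y_n)$. By~\eqref{eq:P_Green} we have $\EE N'\le8\eps\|\phi\|_2^2\lesssim\eps\beta$. So for a small fixed $\eps$ we get $\PP(W\ge\eps\beta/2)\ge c/2$. Letting $L\to\infty$ shows that $\PP(W=\infty)>0$.

It remains to prove a zero-one law. For fixed $x$, the ratio $G(x,\cdot)/G(0,\cdot)$ is bounded above and below. So the event $\{\sum_nG(x,Y_n)=\infty\}$ does not depend on $x$. Let $p(y)$ be its probability given $\omega$ when the chain starts at $y$. Then $p$ is a stationary field and $Pp=p$. Since $P$ is symmetric, mass transport gives $\EE\sum_yP(0,y)(p(y)-p(0))^2=0$, so $p$ is constant in space. By L\'evy's zero-one law its value is 0 or 1, and by ergodicity of $\omega$ this value is deterministic.
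\end{proof}

\subsection{The last exit formula}

The argument below is Lawler's~\cite[Chapter 3]{Law}. Versions in which shift invariance takes the place of independent increments appear in~\cite[Lemma 2.3]{Bar} and~\cite[Section 4.1]{HH}. The latter proves the corresponding criterion on unimodular graphs whose degree has a finite second moment. The degrees of $H$ are not known to satisfy this condition, so we give the proof.

\begin{proof}[Proof of Lemma~\ref{lem:magic}]
Extend $Y$ to a path $(Y_n)_{n\in\Z}$, using a conditionally independent copy for negative times, and let $R$ be its range. Since $P$ is symmetric, the law of $(\omega,Y)$ is invariant under shifting time by $n$ and space by $Y_n$. Let $\mathrm{es}(z)$ be the probability, given $(\omega,Y)$, that a further copy $Y'$ of the chain started at $z$ avoids $R$ at all positive times. Put
\[
\eta_n=\mathrm{es}(Y_n)\,\one\{Y_j\ne Y_n\text{ for all }j>n\}.
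\]
Start $Y'$ at $0$ and decompose according to its last visit to $R$. By~\eqref{eq:P_Green} we get $\sum_{n\in\Z}(8G-\Pi)(Y_0,Y_n)\,\eta_n\le1$. Taking expectations and shifting the $n$th term by $n$ gives
\[
\EE\Bigl[\eta_0\sum_{n\in\Z}(8G-\Pi)(Y_n,0)\Bigr]\le1.
\]
The sum is almost surely infinite, by Proposition~\ref{pro:W} and transience. Hence $\eta_0=0$, and by shift invariance $\eta_n=0$ for all $n$. Every point of $R$ is visited by $Y$ for a last time, so $\mathrm{es}$ vanishes on $R$. Thus $Y'$ visits $R$ infinitely often, and by transience it visits infinitely many points of $R$.

Given $\omega$ and $Y'$, the two halves of $Y$ are iid. So each of them has infinitely many points in common with $Y'$ almost surely. By irreducibility and the Markov property, the same holds for any pair of starting points. Since blocks are finite, the claim for $H$ follows.
\end{proof}

\section{A note on the choice of weights}\label{sec:weights}

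Unlike the law of the minimal spanning tree, the law of the MSA depends on the distribution of the weights~\cite[Section 2]{RS}. We used the memoryless property to obtain the product formula in Lemma~\ref{lem:blocks}, on which everything else rests. We expect Theorem~\ref{thm:tree} to hold for other weights, such as uniform ones, but our proof does not cover them.

\appendix

\section{Finiteness of the blocks}\label{app:finite}

Here $d\ge4$. The idea of combining a reversal with a perturbation of the parameters by a flow comes from Sabot's proof of transience for random walks in Dirichlet environments~\cite{Sab}.

\begin{proof}[Proof of Proposition~\ref{pro:finite}]
Let $A_\infty$ be the union of the occurring blocks that contain $0$. We first show that $\EE\psi(A_\infty)<\infty$.

Let $F(x)=\log(L+|x|^2)$, $\theta(e)=\eps(F(e^-)-F(e^+))$ and $\dv\theta(x)=\sum_{e^-=x}\theta(e)$. The continuous Laplacian of $F$ is at least $(2d-4)/(L+|x|^2)$. So for a large fixed $L$, Taylor's theorem gives
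\[
\dv\theta(x)\le-\frac{\eps}{L+|x|^2},\qquad\qquad\sum_{e^-=x}\theta(e)^2\lesssim\frac{\eps^2}{L+|x|^2}.
\]
Take $\eps$ small, and consider independent exponential weights with rates $1+\theta(e)$. Since $\theta$ is antisymmetric, a block $A$ now occurs with probability
\[
w^\theta(A)=\prod_B\frac{1+\theta(e_B)}{|\partial B|+\sum_{x\in B}\dv\theta(x)}.
\]
Here $B$ ranges over the proper sub-blocks of $A$, and $e_B$ is the edge leaving $B$ in the cycle of its parent. These edges are distinct. Let $\check A$ be obtained from $A$ by reversing every cycle at every level. This changes the sign of each $\theta(e_B)$ and leaves the denominators unchanged. Each denominator is at most $|\partial B|$. Keeping the correction only for singletons, we get for $|A|\ge2$ and small $\eps$ that
\[
\frac{w^\theta(A)+w^\theta(\check A)}2\ge w(A)\prod_B\sqrt{1-\theta(e_B)^2}\ \prod_{x\in A}\Bigl(1+\frac{\dv\theta(x)}{2d}\Bigr)^{-1}\ge w(A)\,e^{c\psi(A)}.
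\]
For $t\ge1$, consider the blocks $A\ni0$ with $\psi(A)>t$ whose child $B$ containing $0$ has $\psi(B)\le t$. This family is closed under reversal, and at most one of its members occurs. Summing over it gives $\PP(\psi(A_\infty)>t)\le e^{-ct}$, so $\EE\psi(A_\infty)<\infty$.

For each vertex take the largest occurring block that contains it and has at most $n$ vertices. These blocks form a translation-invariant partition. Let $A_n$ be the one containing $0$. By mass transport,
\[
\EE\Bigl[\frac1{|A_n|}\sum_{x,y\in A_n}\psi(x-y)\Bigr]=\EE\psi(A_n)\le\EE\psi(A_\infty).
\]
By Fatou's lemma and Lemma~\ref{lem:cap}, almost surely $\limsup_n\cp(A_n)/|\partial A_n|>0$. If $0$ lies in no maximal block, then $|A_n|\to\infty$. In that case there is a rational $\eta>0$ such that infinitely many occurring blocks $A\ni0$ have $\cp(A)\ge\eta|\partial A|$. But by Lemma~\ref{lem:cap}, the expected number of such blocks is at most $\eta^{-1}\sum_{A\ni0}\kappa(A)\cp(A)\le\eta^{-1}$.
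\end{proof}

\section{Decorrelating the Green's function}\label{app:two}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
Let $u=G\one_{S'}$, so that $J=\EE\sum_{y\in S}G(0,y)u(y)$. By H\"older's inequality, \eqref{eq:weak} and~\eqref{eq:G_bounds}, we have $J\lesssim sr^3$. This proves the lemma when $r\le s$.

Suppose that $s<r$. Let $\ell=\lceil\sqrt{sr}\,\rceil$ and $Q=\{0,\dots,\ell-1\}^4$, and let $\bar u(y)$ be the average of $u$ over $y+Q$. By~\eqref{eq:weak} we have $u\lesssim r^2$, and the average of $G(\cdot,y)$ over $y+Q$ is $\lesssim\ell^{-2}$. Applying~\eqref{eq:det} to $G(0,y)G(y+v,z)$ and summing, we get
\[
\EE\sum_{y\in S}G(0,y)\bar u(y)\le g(S)\sup_xg(S'-x)+Cs^4r^2\ell^{-2}.
\]
The last term is $\lesssim s^2r^2(s/r)$.

It remains to replace $\bar u$ by $u$. Let $v\in Q$ and $t>0$. By translation invariance and~\eqref{eq:G_bounds},
\[
\EE\sum_z\bigl|G(y,z)\wedge t-G(y+v,z)\wedge t\bigr|^2=\EE\sum_x\bigl|G(x,0)\wedge t-G(x+v,0)\wedge t\bigr|^2\lesssim\ell^2t.
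\]
Using Cauchy--Schwarz on $S'$ and the last bound in~\eqref{eq:weak}, we get $\EE|u(y)-u(y+v)|\lesssim r^2\ell\sqrt t+1/t$. With $t=(r^2\ell)^{-2/3}$ this is $\lesssim r^2(\ell/r)^{2/3}$. Since $u\lesssim r^2$, it follows that $\EE|u(y)-\bar u(y)|^4\lesssim r^8(\ell/r)^{2/3}$. By H\"older's inequality and~\eqref{eq:weak},
\[
\EE\sum_{y\in S}G(0,y)|u(y)-\bar u(y)|\lesssim s\,\Bigl(\sum_{y\in S}\EE|u(y)-\bar u(y)|^4\Bigr)^{1/4}\lesssim s^2r^2\Bigl(\frac\ell r\Bigr)^{1/6}\lesssim s^2r^2\Bigl(\frac sr\Bigr)^{1/12}.\qedhere
\]
\end{proof}

\end{document}
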